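\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\triv}{\underline{\mathbb C}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\newcommand{\cK}{\mathcal K}
\newcommand{\bM}{\mathbf M}
\newcommand{\bF}{\mathbf F}
\newcommand{\bW}{\mathbf W}
\newcommand{\one}{\mathbf 1}
\newcommand{\res}{\mathbin{\llcorner}}

\title{Grafting vortices and min-max widths\\ in codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the min-max values of the self-dual $U(1)$ Yang--Mills--Higgs energies converge to $2\pi$ times the Almgren--Pitts widths of area in codimension two. This holds on every closed oriented Riemannian manifold of dimension at least three, for every line bundle and any number of parameters. Parise, Pigati and Stern had obtained one inequality, for one and two parameters. We obtain the other by grafting configurations of small energy onto a fixed one, using the tensor product.
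\end{abstract}

\section{Introduction}

Taubes \cite{T} discovered that solutions of suitably perturbed Seiberg--Witten equations on a symplectic 4-manifold concentrate along holomorphic curves, and resemble planar vortices in the normal directions. Pigati and Stern \cite{PS} found that concentration persists when there is no symplectic structure. For a section $u$ and a connection $\nabla$, with curvature $-iF$, on a Hermitian line bundle over a closed Riemannian $n$-manifold $M$, they considered
\begin{equation}\label{energy}
E_\e(u,\nabla)=\int_M e_\e,\qquad e_\e=|\nabla u|^2+\e^2|F|^2+\frac{(1-|u|^2)^2}{4\e^2}.
\end{equation}
They showed that critical points of bounded energy concentrate, as $\e\to0$, on stationary integral varifolds of dimension $n-2$, and they produced such critical points by min-max.

There are thus two min-max constructions of minimal varieties in codimension two. The older one, due to Almgren and Pitts \cite{A,P}, assigns a width $\bW(\alpha)$ to a homotopy class $\alpha$ of families of integral $(n-2)$-cycles. The newer one assigns to the same class a number $\cW_\e(\alpha)$. Parise, Pigati and Stern \cite{PPS} proved that $E_\e$ $\Gamma$-converges to $2\pi$ times the area, and that
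\begin{equation}\label{known}
2\pi\bW(\alpha)\le\liminf_{\e\to0}\cW_\e(\alpha)
\end{equation}
for classes in the first and second homotopy groups. The opposite inequality was left open, as was the comparison for more parameters. For hypersurfaces and the Allen--Cahn energy the analogue of \eqref{known} is due to Guaraco \cite{G} and Gaspar--Guaraco \cite{GG}, and equality is a theorem of Dey \cite{D}. The constructions of \cite{BdP,DP} realize a single nondegenerate minimal submanifold as a concentration set, but do not produce families.

In this article we show that
\begin{equation}\label{goal}
\lim_{\e\to0}\cW_\e(\alpha)=2\pi\bW(\alpha)
\end{equation}
for every class $\alpha$, with any finite complex as parameter space. The precise statement is Theorem \ref{main}. In particular, the varifold obtained from the min-max construction of \cite{PS} has mass exactly equal to the Almgren--Pitts width.

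The difficulty is that $\Gamma$-convergence treats one cycle at a time. It attaches a configuration of nearly optimal energy to each member of a sweepout, but gives no way to join these configurations continuously without raising the energy. We join them with the operation that Jabuka \cite{J} used to graft Seiberg--Witten monopoles: multiply the sections and take the tensor product of the connections. This corresponds to adding the cycles. In \cite{J} the two factors concentrate on disjoint sets. Here they overlap, but one of them has small energy, and the square root of \eqref{energy} is subadditive under the product. Neighbouring members of a sweepout differ by a cycle of small mass, and we arrange that the attached configurations differ by factors of small energy. Only these factors then have to be deformed, and for them no sharp estimate is needed.

Section 2 sets up the two min-max problems and lists the results we quote from \cite{PS,PPS}. Section 3 contains the grafting construction, which proves the upper bound in \eqref{goal}. Section 4 compares it with the hypersurface case and with the grafting of monopoles. Section 5 proves the converse, extending \eqref{known} to all parameter spaces.

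\section{The two min-max problems}

\subsection{Pairs and their product}

Throughout, $M$ is closed, connected and oriented, and $n\ge3$.  We write $\Delta\ge0$ for the Hodge Laplacian, $H$ for the harmonic projection and $G$ for the Green operator. On the Hermitian line bundle $L$ fix a unitary connection $\nabla^0$ with harmonic curvature $-iF_0$. On the trivial bundle $\triv$ take $\nabla^0=d$.

A \emph{pair} $(u,A)$ consists of a section $u$ of $L$ and a real 1-form $A$, both of class $W^{1,2}$, with $|u|\le1$ and $d^*A=0$. It determines $\nabla=\nabla^0-iA$ and $F=F_0+dA$. Truncating $u$ and passing to the Coulomb gauge do not increase the energy, so these normalizations are harmless. The remaining gauge group is the group
$$\cG\cong S^1\times H^1(M;\Z)$$
of harmonic maps $\gamma:M\to S^1$, acting by $(u,A)\mapsto(\gamma u,A-i\gamma^{-1}d\gamma)$. Let $\cM(L)$ be the space of pairs with $u\not\equiv0$, with the $W^{1,2}$ topology, modulo $\cG$. The energy is continuous on it. If $u\equiv0$ the energy is at least $\mathrm{vol}(M)/4\e^2$, so this case never occurs in the constructions below once $\e$ is small. The \emph{vacuum} is $\one=[1,0]\in\cM(\triv)$.

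For $\Psi=[u,A]\in\cM(L)$ and $\Theta=[u',A']\in\cM(\triv)$ put
$$\Psi\Theta=[uu',A+A'],\qquad |\Psi|_\e=E_\e(\Psi)^{1/2}.$$

\begin{lemma}\label{product}
The product is continuous, and
\begin{equation}\label{triangle}
|\Psi\Theta|_\e\le|\Psi|_\e+|\Theta|_\e .
\end{equation}
If the section of $\Psi$ is nonzero almost everywhere, then $\Psi\Theta=\Psi\Theta'$ implies $\Theta=\Theta'$.
\end{lemma}

\begin{proof}
Continuity follows from the Leibniz rule and dominated convergence. Since $|u|,|u'|\le1$, we have
$$|\nabla(uu')|\le|\nabla u|+|\nabla' u'|,\qquad 1-|uu'|^2\le(1-|u|^2)+(1-|u'|^2).$$
The curvatures add, so Minkowski's inequality gives \eqref{triangle}. For the last claim, subtract the connections and divide by the section.
\end{proof}

A Lipschitz function $\xi:M\to[0,1]$ is regarded as the pair $(\xi,0)$ and called a \emph{real pair}. Term by term one sees that
\begin{equation}\label{real}
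|1-t+t\xi|_\e\le|\xi|_\e\qquad(0\le t\le1).
\end{equation}
The current and the Jacobian of a pair are $j=\langle\nabla u,iu\rangle$ and $J=F+dj$, where the inner product is real. The form $J$ is the sum of $(1-|u|^2)F$ and a quadratic expression in $\nabla u$. Hence $|J|\le Ce_\e$.

\subsection{The section attached to a cycle}

We identify $(n-p)$-currents with distributional $p$-forms, with signs chosen so that $\partial=d$. The mass is $\bM(T)$ and the mass measure is $\|T\|$. Let $\cZ(L)$ be the set of integral $(n-2)$-cycles Poincar\'e dual to $c_1(L)$. Its flat topology is given by the distance $\bF(T-T')$, where $\bF(D)$ is the infimum of the masses of integral currents with boundary $D$. By the isoperimetric inequality, $\bF(D)\le C\bM(D)$ when $\bM(D)$ is small.

Cycles and pairs will be compared in a larger space. Let $\cN(L)$ consist of all $(u,a)$, with $u\not\equiv0$ a measurable section, $|u|\le1$, and $a$ a harmonic 1-form, modulo $\cG$. Let $d$ be the quotient of the $L^1$ distance. Define
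$$\pi:\cM(L)\to\cN(L),\qquad \pi[u,A]=[u,HA].$$
Directly from the definitions,
\begin{equation}\label{dist}
d(\pi(\Psi\Theta),\pi\Psi)\le d(\pi\Theta,\one).
\end{equation}

For a unit section $w$ of class $W^{1,1}$ write $\nabla^0w=iA_ww$. The next lemma provides a version of the canonical harmonic map of \cite{BBH}; compare also \cite{ABO}.

\begin{lemma}\label{canonical}
For each $T\in\cZ(L)$ there is a unit section $w=w_T$ of class $W^{1,1}$, unique up to $\cG$, such that
\begin{equation}\label{char}
d^*A_w=0,\qquad F_0+dA_w=2\pi T.
\end{equation}
If $D\in\cZ(\triv)$, then $w_{T+D}=w_Tw_D$ up to $\cG$. The map
$$\Gamma:\cZ(L)\to\cN(L),\qquad\Gamma(T)=[w_T,HA_{w_T}],$$
is injective and Lipschitz.
\end{lemma}

\begin{proof}
If $\gamma$ is the quotient of two solutions, then $\gamma^{-1}d\gamma$ is harmonic, so $\gamma\in\cG$. This gives uniqueness. The product formula and injectivity follow from \eqref{char}.

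Let $D=\partial Q$ with $Q$ integral, and set
\begin{equation}\label{theta}
\theta=-2\pi Gd^*Q,\qquad A=2\pi Q+d\theta=2\pi(HQ+d^*GD).
\end{equation}
Then $A\in L^1$. So $\theta$ has bounded variation, no Cantor part, and jumps in $2\pi\Z$. By the chain rule $w_D=e^{i\theta}$ is of class $W^{1,1}$, with $A_{w_D}=A$. It solves \eqref{char} for $D$, and $\|\theta\|_1+\|HA\|_1\le C\bM(Q)$.

It remains to solve \eqref{char} for one cycle in $\cZ(L)$. Take the zero set of a transverse section $u_0$, put $w_0=u_0/|u_0|$, and let $w=\exp(-iGd^*A_{w_0})w_0$. The product formula and the preceding estimate now give existence for all $T$, together with the Lipschitz bound.
\end{proof}

We also need a modification of $\pi$. For a pair with current $j$ put $\chi=Gd^*j$ and
$$\nu[u,A]=[e^{-i\chi}u,\,H(A+j)].$$
Replacing $j$ by $tj$ shows that $\nu$ is homotopic to $\pi$. Moreover $d(\nu\Psi,\pi\Psi)\le C|\Psi|_\e$.

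\begin{lemma}\label{converge}
Suppose that $E_{\e_m}(\Psi_m)$ is bounded, that $\e_m^2E_{\e_m}(\Psi_m)\to0$, and that $J(\Psi_m)\to2\pi T$ as currents, with $T\in\cZ(L)$. Then $\nu\Psi_m\to\Gamma(T)$.

In particular, for $\Theta\in\cM(\triv)$ we have $d(\pi\Theta,\one)\to0$ as $|\Theta|_\e\to0$, uniformly in $\e\le1$.
\end{lemma}

\begin{proof}
Omit the index $m$. Put $\tilde u=e^{-i\chi}u$ and $B=A+j-d\chi$. Then $d^*B=0$ and $F_0+dB=J$, so $B=HB+d^*GJ$. Acting by $\cG$, we make $HB$ bounded. As $J$ is bounded in $L^1$, the forms $B$ are precompact in $L^p$ for $1<p<n/(n-1)$. Next,
$$\nabla^0\tilde u=iB\tilde u+e^{-i\chi}(\nabla u-iju),\qquad
\langle\nabla^0\tilde u,i\tilde u\rangle=|u|^2B+(1-|u|^2)j .$$
By the first identity, every subsequence has a further subsequence along which $\tilde u$ converges to some $w$, weakly in $W^{1,p}$ and almost everywhere. Since $1-|u|^2\to0$ in $L^2$, we have $|w|=1$, and the second identity gives $A_w=\lim B$. Thus $w$ solves \eqref{char}, which proves the first claim. The second is the case $T=0$.
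\end{proof}

\subsection{Homotopy classes and widths}

The maps $\pi$ and $\Gamma$ are weak homotopy equivalences. Indeed, $\cM(L)$ and $\cN(L)$ are quotients of weakly contractible spaces by free proper actions of $\cG$. Their only nonzero homotopy groups are therefore $\pi_1=H^1(M;\Z)$ and $\pi_2=\Z$. By \cite{A}, those of $\cZ(L)$ are $H_{n-1}(M;\Z)$ and $H_n(M;\Z)$, a family being sent to the cycle that it sweeps out. In \eqref{theta}, a cycle $Q$ gives an element of $\cG$ with $A=2\pi HQ$. A boundary $Q=\partial P$ gives the constant $e^{2\pi i\bar P}$, where $\bar P$ is the mean value of the integer-valued function $P$. Hence $\Gamma$ induces Poincar\'e duality, up to sign.

We may thus label families on both sides by classes $\alpha\in[X,\cN(L)]$, where $X$ is a finite simplicial complex. This identification only serves to match our definitions with the customary ones. The proofs use just the following fact.

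\begin{lemma}\label{close}
There is $r_0>0$ with the following property. Suppose $h,h':X\to\cN(L)$ are continuous, and for each $x$ both $h(x)$ and $h'(x)$ lie within $r_0$ of one point of the image of $\Gamma$. Then $h$ and $h'$ are homotopic, by a homotopy that is stationary where they agree.
\end{lemma}

\begin{proof}
Given a representative $(u,a)$ of $h(x)$, choose a representative $(u',a')$ of $h'(x)$ within $2r_0$ of it. For small $r_0$ this determines $a'$, and determines $u'$ up to a constant phase. Also $\int u'\bar u\ne0$. Fix the phase by making this integral positive, and interpolate linearly. The construction is continuous and $\cG$-equivariant.
\end{proof}

A \emph{discrete family} on $X$ is a map $\phi$ from the vertices of some triangulation of $X$ to $\cZ(L)$. Its \emph{fineness} $\mathbf f(\phi)$ is the maximum of $\bM(\phi(v)-\phi(v'))$ over adjacent vertices. We say that $\phi$ \emph{belongs to} $\alpha$ if some $h\in\alpha$ satisfies
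$$d(h(x),\Gamma(\phi(v)))<r_0$$
whenever $x$ lies in a simplex with vertex $v$. By Lemma \ref{close} there is at most one such class. When the fineness is small, it is the class of Almgren's continuous extension of $\phi$.

Let $\Pi$ be a nonempty collection of homotopy classes, possibly with different parameter spaces. Define
\begin{align*}
\bW(\Pi)&=\lim_{\delta\to0}\ \inf\Big\{\max_v\bM(\phi(v)):\ \phi\text{ belongs to a class in }\Pi,\ \mathbf f(\phi)\le\delta\Big\},\\
\cW_\e(\Pi)&=\inf\Big\{\max_XE_\e\circ\Psi:\ \Psi:X\to\cM(L)\text{ continuous},\ [\pi\circ\Psi]\in\Pi\Big\}.
\end{align*}
The first number is the Almgren--Pitts width. Pitts \cite{P} uses cubical grids, and simplicial approximation passes between these and triangulations at the cost of a bounded factor in the fineness.

When $L=\triv$ we also allow \emph{based} classes. For these, all maps and homotopies are required to send a given subcomplex $Y\subset X$ to the vacuum, or to the zero cycle.

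\begin{theorem}\label{main}
Let $M$ be a closed connected oriented Riemannian manifold of dimension $n\ge3$, and let $L\to M$ be a Hermitian line bundle. Let $\Pi$ be a nonempty collection of free or based homotopy classes whose parameter spaces have bounded dimension. Then
$$\lim_{\e\to0}\cW_\e(\Pi)=2\pi\,\bW(\Pi).$$
\end{theorem}

A single class on a circle or a 2-sphere gives equality in \eqref{known}. For another example, let $\lambda\in H^2(\cN(L);\Z)$ be the class defined by evaluating gauge transformations at a point of $M$. Let $\Pi_p$ consist of the classes on complexes of dimension at most $2p$ that pull $\lambda^p$ back to a nonzero class. The theorem then shows that the whole codimension-two volume spectrum $\bW(\Pi_p)$, $p\ge1$, is the limit of its gauge-theoretic counterpart.

\subsection{Known facts about the energy}

The Euler--Lagrange equations of \eqref{energy} are
\begin{equation}\label{EL}
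\nabla^*\nabla u=\frac{1}{2\e^2}(1-|u|^2)u,\qquad \e^2d^*F=j.
\end{equation}
The gradient flow is
$$\partial_tu=-\nabla^*\nabla u+\frac{1}{2\e^2}(1-|u|^2)u,\qquad\partial_tA=-d^*F+\e^{-2}j.$$
We quote four results.

\begin{itemize}
\item[(K1)] \cite[Section 6]{PPS} For smooth initial data with $|u|\le1$, the flow exists for all time and depends continuously on the data. It preserves $|u|\le1$, does not increase $E_\e$, and commutes with gauge transformations.
\item[(K2)] \cite[Section 6]{PPS} If the initial energy is at most $\Lambda$ and $\e$ is small, then at time $2$ one has $\int_{B_r(p)}e_\e\le C(M,\Lambda)r^{n-2}$ for all $p\in M$ and $\e\le r\le1$.
\item[(K3)] \cite[Theorem 1.2]{PPS} Let $\e_m\to0$, and let $\Psi_m$ be smooth pairs with bounded $E_{\e_m}(\Psi_m)$. Along a subsequence, $J(\Psi_m)\to2\pi T$ for some $T\in\cZ(L)$, and $2\pi\bM(T)\le\liminf E_{\e_m}(\Psi_m)$.
\item[(K4)] \cite[Section 7 and Appendix]{PS} A pair that solves \eqref{EL} weakly is smooth. There are $c_0,\e_0>0$, depending only on $M$, such that for $\e\le\e_0$ every solution has energy $0$ or at least $c_0$.
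\end{itemize}

The flow can be applied to any compact family in $\cM(L)$ after a preliminary smoothing. For a short time, apply the heat semigroup of $\Delta$ to $A$, and that of the connection $\nabla^0-iHA$ to $u$. This is $\cG$-equivariant, preserves $|u|\le1$, and raises the energy as little as we wish. The resulting family is continuous in $C^\infty$. Running the flow and restoring the Coulomb gauge then gives a deformation in $\cM(L)$. Both steps fix the vacuum.

\section{Grafting along a sweepout}

\subsection{Making the cycles polyhedral and of multiplicity one}

A \emph{system of faces} is a finite set of smoothly embedded, oriented, closed $(n-2)$-simplices in $M$, any two of which meet in an $\mathcal H^{n-2}$-null set. We must approximate several cycles at once, keeping control of their differences.

\begin{lemma}\label{poly}
Let $\phi_v\in\cZ(L)$ be finitely many cycles, and let $\delta>0$. There are a system of faces and cycles $T_v\in\cZ(L)$, each a combination of the faces with coefficients in $\{0,\pm1\}$, such that for all $v,v'$
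\begin{gather*}
\bF(T_v-\phi_v)\le\delta,\qquad\bM(T_v)\le\bM(\phi_v)+\delta,\\
\bM(T_v-T_{v'})\le\bM(\phi_v-\phi_{v'})+\delta .
\end{gather*}
If $\phi_v=0$, then $T_v=0$.
\end{lemma}

\begin{proof}
The first two steps adapt the usual polyhedral approximation \cite[Section 4.2]{F}. Put $\mu=\sum_v\|\phi_v\|$. Choose a smooth triangulation of $M$ whose $(n-1)$-skeleton is $\mu$-null; a generic isotopy achieves this. It identifies $M$ with a polyhedron in some $\mathbb R^N$, and we fix a piecewise linear retraction of a neighbourhood onto this polyhedron. Masses are always Riemannian. Let $\eta>0$ be small. The constants below do not depend on $\eta$.

\emph{Step 1.} For $\mu$-almost every $p$ there are an oriented $C^1$ submanifold $V$ through $p$ and integers $\theta_v$, not all zero, with
$$\|\phi_v-\theta_vV\|(B_r(p))=o(r^{n-2})\quad\text{for all }v.$$
Let $B$ be a sufficiently small ball about $p$. Let $V'$ be a convex polytope in the affine tangent plane of $V$ that nearly fills the intersection of this plane with $B$. Near $p$ the submanifold $V$ is a graph of small slope over the plane. The straight-line homotopy therefore gives
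$$\phi_v\res B=\theta_vV'+R+\partial Q,\qquad\bM(R)+\bM(Q)\le\eta\mu(B).$$
Also $|\theta_v|\bM(V')$ and $|\theta_v-\theta_{v'}|\bM(V')$ differ from $\|\phi_v\|(B)$ and $\|\phi_v-\phi_{v'}\|(B)$ by at most $\eta\mu(B)$. By the Vitali theorem, finitely many disjoint such balls cover all but $\eta$ of the mass of $\mu$. Summing, we obtain polyhedral chains $P_v$ with
\begin{gather*}
\phi_v=P_v+R_v+\partial Q_v,\qquad\bM(R_v)+\bM(Q_v)\le C\eta,\\
\bM(P_v)\le\bM(\phi_v)+C\eta,\qquad\bM(P_v-P_{v'})\le\bM(\phi_v-\phi_{v'})+C\eta.
\end{gather*}

\emph{Step 2.} The boundary $\partial R_v=-\partial P_v$ is polyhedral. Apply the deformation theorem \cite[4.2.9]{F} in $\mathbb R^N$ with a very fine grid, and then the retraction. This gives $R_v=R_v'+\partial Q_v'$, where $R_v'$ is polyhedral and $\bM(R_v')+\bM(Q_v')\le C\eta$. For small $\eta$, the polyhedral cycles $P_v+R_v'$ satisfy the required inequalities with $\delta/2$ in place of $\delta$.

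\emph{Step 3.} After a common subdivision these cycles have the form $\sum_\Sigma\theta^v_\Sigma\Sigma$. For each $\Sigma$ and each $l\le\max_v|\theta_\Sigma^v|$, choose a generic point very near the barycentre of $\Sigma$, in the interior of an $n$-simplex containing $\Sigma$. Let $\Sigma_l$ be the cone over $\partial\Sigma$ with this point as apex. The $(n-2)$-simplices of all these cones form a system of faces. Since $\partial\Sigma_l=\partial\Sigma$, the chains
$$T_v=\sum_\Sigma\operatorname{sgn}(\theta_\Sigma^v)\sum_{l\le|\theta^v_\Sigma|}\Sigma_l$$
are cycles. The absolute values of the coefficients of the $\Sigma_l$ in $T_v-T_{v'}$ add up to $|\theta^v_\Sigma-\theta^{v'}_\Sigma|$. As the apexes tend to the barycentres, $\bM(\Sigma_l)\to\bM(\Sigma)$ and $\bF(\Sigma_l-\Sigma)\to0$. The lemma follows.
\end{proof}

\subsection{Producing a pair from a cycle}

Recovery sequences for a single cycle were constructed in \cite{PPS}. We need a construction that turns sums into products. For this reason we take the connection to depend linearly on the cycle.

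In polar coordinates on the plane, the configuration $u=f(r)e^{i\vartheta}$, $A=(1-b(r))d\vartheta$ has energy
$$\mathcal E(f,b)=2\pi\int_0^\infty\Big(f'^2+\frac{f^2b^2}{r^2}+\frac{b'^2}{r^2}+\frac{(1-f^2)^2}{4}\Big)r\,dr$$
for $\e=1$. The radial vortex \cite{JT} has $f(0)=0$, $b(0)=1$ and $\mathcal E=2\pi$, and $1-f$ and $b$ decay exponentially.

Given $\delta>0$, we can choose $f$ and $b$ with $\mathcal E(f,b)\le2\pi(1+\delta)$ and with the following properties. The function $f$ is smooth, equals $1$ for large $r$, and satisfies $0<f(r)\le\min(1,Cr)$ for $r>0$. The function $b$ is a finite sum
$$b(r)=\sum_ia_ie^{-r^2/4t_i},\qquad t_i>0,\qquad\sum_ia_i=1.$$
To see this, first cut off the function $1-f$ of the vortex at a large radius. In the variable $s=r^2$, the energy is then continuous for $b\in W^{1,2}(0,\infty)$. The exponentials $e^{-cs}$, $c>0$, span a dense subspace of this space, as one checks with the Laplace transform. Finally, rescale the approximation so that $b(0)=1$. We fix such $f$ and $b$.

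Let $S$ be a system of faces, and let $T=\sum_{\Sigma\in S}c_\Sigma\Sigma$ lie in $\cZ(L)$. Some of the integers $c_\Sigma$ may vanish. With $d_\Sigma=\operatorname{dist}(\cdot,\Sigma)$, define
$$\rho_S=\prod_{\Sigma\in S}f(d_\Sigma/\e),\qquad
P(S,T)=\Big[\rho_Sw_T,\ \sum_ia_ie^{-\e^2t_i\Delta}A_{w_T}\Big].$$
The heat semigroup fixes harmonic forms and preserves co-closed ones. So $P(S,T)$ is independent of the choice of $w_T$, and
\begin{equation}\label{nearGamma}
d(\pi P(S,T),\Gamma(T))\le\|1-\rho_S\|_1\to0\qquad(\e\to0).
\end{equation}
The same definition applies on $\triv$, where $P(S,0)$ is the real pair $\rho_S$.

\begin{proposition}\label{recovery}
The configuration $P(S,T)$ lies in $\cM(L)$, and
$$\limsup_{\e\to0}E_\e(P(S,T))\le\mathcal E(f,b)\sum_{\Sigma\in S}\max(1,c_\Sigma^2)\,\bM(\Sigma).$$
\end{proposition}

\begin{proof}
Let $A$ be the connection form of $P(S,T)$. It is smooth. Put $\beta=A_{w_T}-A$. By \eqref{char} we have $\Delta A_{w_T}=2\pi d^*T$, and so
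$$F=2\pi\sum_ia_ie^{-\e^2t_i\Delta}T,\qquad
\beta=2\pi\sum_ia_i\int_0^{\e^2t_i}d^*e^{-t\Delta}T\,dt.$$
Also $|\nabla u|^2=|d\rho_S|^2+\rho_S^2|\beta|^2$.

For each face $\Sigma$, the Gaussian bounds for the heat kernel and the bound $\|\Sigma\|(B_r)\le Cr^{n-2}$ give
$$|e^{-t\Delta}\Sigma|\le Ct^{-1}e^{-d_\Sigma^2/Ct},\qquad
|d^*e^{-t\Delta}\Sigma|\le Ct^{-3/2}e^{-d_\Sigma^2/Ct}$$
for small $t$. Thus $\Sigma$ contributes at most $Cd_\Sigma^{-1}e^{-d_\Sigma^2/C\e^2}$ to $|\beta|$. Since $\rho_S\le Cd_\Sigma/\e$, we obtain
\begin{equation}\label{dominate}
e_\e\le C\e^{-2}\sum_{\Sigma\in S}e^{-d_\Sigma^2/C\e^2}.
\end{equation}
In particular the section is Lipschitz. Moreover, every weak limit of the energy measures is bounded by $C\sum_\Sigma\|\Sigma\|$.

It therefore suffices to identify such a limit near an interior point of a face $\Sigma$ that lies on no other face. These points have full measure, and near them the other faces contribute only exponentially small terms. Use Fermi coordinates $(y,\e z)$, with $y\in\Sigma$ and $z\in\mathbb R^2\setminus\{0\}$. After rescaling by $\e$, the metric converges to the Euclidean metric and $\Sigma$ converges to a plane. The heat kernel and its first derivatives converge to their Euclidean counterparts. In the plane,
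$$2\pi\int_0^td^*e^{-s\Delta}\delta_0\,ds=e^{-r^2/4t}d\vartheta .$$
Hence $\e^2e_\e(y,\e z)$ converges to the energy density at $z$ of the profiles $(f,c_\Sigma b)$. By \eqref{dominate} and dominated convergence, the limit measure near our point is $\mathcal E(f,c_\Sigma b)\|\Sigma\|$. Finally, $\mathcal E(f,cb)\le\max(1,c^2)\,\mathcal E(f,b)$.
\end{proof}

\subsection{Contracting families of small energy}

The next lemma concerns only the trivial bundle. What matters is that its threshold does not depend on $\e$.

\begin{lemma}\label{contract}
There is $\kappa_0>0$, depending only on $M$, such that the following holds for all small $\e$, all $0<\kappa\le\kappa_0$ and all $l\ge1$. Every continuous map $\Theta:\partial B^l\to\cM(\triv)$ with $|\Theta|_\e\le\kappa$ has a continuous extension to $B^l$ with $|\Theta|_\e\le2\kappa$.
\end{lemma}

\begin{proof}
Choose $\kappa_0$ with $4\kappa_0^2<c_0$, where $c_0$ is as in (K4), and fix $\e\le\e_0$. Smooth the family, keeping $|\Theta|_\e\le2\kappa$, and run the gradient flow.

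We claim that the energy tends to zero along each flow line. Choose times $t_m\to\infty$ at which \eqref{EL} holds up to errors tending to zero in $L^2$. In the Coulomb gauge with $HA_m$ bounded, the pairs $(u_m,A_m)$ are bounded in $W^{1,2}$. A subsequence converges weakly in $W^{1,2}$, and strongly in $L^2$, to a weak solution of \eqref{EL} with energy less than $c_0$. By (K4) this energy is zero. Hence $|u_m|\to1$ in $L^2$. Pairing the two equations with $u_m$ and $A_m$ gives
\begin{align*}
\int|\nabla u_m|^2&=\frac1{2\e^2}\int(1-|u_m|^2)|u_m|^2+o(1)\to0,\\
\e^2\int|dA_m|^2&=\int\langle j_m,A_m\rangle+o(1)\to0.
\end{align*}
This proves the claim. By Dini's theorem the convergence is uniform on $\partial B^l$.

Next, for fixed $\e$, pairs whose energy tends to zero converge to $\one$ in $\cM(\triv)$. Indeed $A-HA\to0$ in $W^{1,2}$, and we may assume that $HA$ converges. The identity $du=\nabla u+iAu$ then gives strong subconvergence of $u$ in $W^{1,2}$. The limit has zero energy, so it lies in the orbit of $(1,0)$.

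The flow therefore carries the family into an arbitrarily small neighbourhood of $\one$. There each point has a unique representative near $(1,0)$ with $\int u$ real and positive. Contract these representatives linearly to $(1,0)$. By continuity of the energy, this last step also keeps $|\Theta|_\e\le2\kappa$.
\end{proof}

\subsection{Filling in the simplices}

Let $\phi$ be a discrete family that belongs to a class $\alpha$, on a complex $X$ of dimension at most $k$. Suppose $\bM(\phi(v))\le W$ for all $v$ and $\mathbf f(\phi)\le\delta\le1$. Apply Lemma \ref{poly} to the cycles $\phi(v)$, and choose $f$ and $b$ for the same $\delta$. Let $S_v$ be the set of faces that occur in $T_v$, and put
$$P_v=P(S_v,T_v).$$
By Proposition \ref{recovery}, for small $\e$,
\begin{equation}\label{vertex}
|P_v|_\e\le N_*:=\big(2\pi(1+\delta)(W+2\delta)\big)^{1/2}.
\end{equation}

For vertices $v,v'$ of a common simplex, let $S_{vv'}$ be the set of faces on which the coefficients of $T_v$ and $T_{v'}$ differ. Its total area is at most $2\delta$, and it contains $S_v\setminus S_{v'}$ and $S_{v'}\setminus S_v$. Define a real pair $\xi_{vv'}$ and a pair $\Theta_{vv'}$ on $\triv$ by
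$$\xi_{vv'}=\rho_{S_v\setminus S_{v'}}\,\rho_{S_{vv'}},\qquad
\Theta_{vv'}=\rho_{S_{v'}\setminus S_v}\,P(S_{vv'},T_{v'}-T_v).$$
Then
\begin{equation}\label{edge}
\xi_{vv'}P_{v'}=P_v\Theta_{vv'}.
\end{equation}
Indeed, both sides have modulus $\rho_{S_v\cup S_{v'}}\rho_{S_{vv'}}$, and their phases and connections agree by Lemma \ref{canonical}. The coefficients of $T_{v'}-T_v$ have absolute value at most $2$. So Proposition \ref{recovery} and \eqref{triangle} give a universal constant $C_1$ such that, for small $\e$,
\begin{equation}\label{small}
|\xi_{vv'}|_\e,\ |\Theta_{vv'}|_\e\le C_1\sqrt\delta .
\end{equation}

Relation \eqref{edge} takes the place of division, which is not available for pairs. We propagate it over the skeleta of $X$. Set
$$\kappa^{(0)}=0,\qquad\kappa^{(l)}=4(l+1)\big(\kappa^{(l-1)}+C_1\sqrt\delta\big).$$
Then $\kappa^{(k)}\le C_k\sqrt\delta$. We assume $\delta$ so small that $\kappa^{(k)}\le\kappa_0$.

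\begin{proposition}\label{graft}
For all small $\e$ there is a continuous map $\Psi:X\to\cM(L)$, with $\Psi(v)=P_v$ at the vertices, that has the following property. For each $l$-simplex $\sigma$ there are a vertex $v_\sigma$ of $\sigma$, a real pair $\xi_\sigma$ and a continuous map $\Theta_\sigma:\sigma\to\cM(\triv)$ such that, on $\sigma$,
\begin{equation}\label{induct}
\xi_\sigma\Psi=P_{v_\sigma}\Theta_\sigma,\qquad
|\xi_\sigma|_\e,\ |\Theta_\sigma|_\e\le\kappa^{(l)},\qquad
|\Psi|_\e\le N_*+\kappa^{(l)} .
\end{equation}
In the based case $\Psi=\one$ on $Y$.
\end{proposition}

\begin{proof}
We use induction on $l$. At a vertex, take $\xi_\sigma=\Theta_\sigma=\one$ and use \eqref{vertex}. On simplices of $Y$, take all three of $\Psi$, $\xi_\sigma$ and $\Theta_\sigma$ equal to $\one$.

Let $\sigma$ be any other $l$-simplex, with facets $\tau_0,\dots,\tau_l$. Choose a vertex $v$ of $\sigma$, and write $v_i=v_{\tau_i}$. Put
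$$\xi_i=\xi_{\tau_i}\,\xi_{vv_i},\qquad\xi=\xi_0\xi_1\cdots\xi_l .$$
By \eqref{edge} and the inductive hypothesis, on $\tau_i$ we have
$$\xi\Psi=P_v\Theta,\qquad\text{where}\quad\Theta=\Theta_{vv_i}\,\Theta_{\tau_i}\prod_{i'\ne i}\xi_{i'} .$$
The section of $P_v$ is nonzero almost everywhere. By the cancellation property in Lemma \ref{product}, these formulas for $\Theta$ agree where two facets meet. They therefore define a continuous map $\Theta:\partial\sigma\to\cM(\triv)$. By \eqref{triangle} and \eqref{small},
$$|\xi|_\e,\ |\Theta|_\e\le\kappa:=(l+1)\big(\kappa^{(l-1)}+C_1\sqrt\delta\big).$$
Lemma \ref{contract} extends $\Theta$ to a map $\widetilde\Theta$ on $B^l$ with $|\widetilde\Theta|_\e\le2\kappa$.

Write $\sigma$ as a collar $\partial\sigma\times[0,1]$ with the ball $B^l$ attached at $t=1$. Define
$$\Psi(x,t)=(1-t+t\xi)\,\Psi(x)\quad\text{on the collar},\qquad
\Psi=P_v\widetilde\Theta\quad\text{on the ball}.$$
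The two definitions agree at $t=1$. By \eqref{triangle} and \eqref{real},
$$|\Psi|_\e\le N_*+\kappa^{(l-1)}+2\kappa\le N_*+\kappa^{(l)}.$$
Finally take $v_\sigma=v$ and $\xi_\sigma=\xi$. Let $\Theta_\sigma$ equal $(1-t+t\xi)\Theta$ on the collar and $\xi\widetilde\Theta$ on the ball. This map is continuous, satisfies $\xi_\sigma\Psi=P_v\Theta_\sigma$, and has $|\Theta_\sigma|_\e\le3\kappa\le\kappa^{(l)}$.
\end{proof}

It remains to identify the homotopy class. Let $x\in\sigma$, and let $v'$ be any vertex of $\sigma$. By \eqref{induct} and \eqref{dist},
\begin{align*}
d\big(\pi\Psi(x),\Gamma(\phi(v'))\big)\le{}& d(\pi\xi_\sigma,\one)+d(\pi\Theta_\sigma(x),\one)\\
&+d\big(\pi P_{v_\sigma},\Gamma(T_{v_\sigma})\big)+d\big(\Gamma(T_{v_\sigma}),\Gamma(\phi(v'))\big).
\end{align*}
By Lemma \ref{converge}, the first two terms tend to zero with $\delta$, uniformly in $\e$. The third tends to zero with $\e$, by \eqref{nearGamma}. The fourth is at most $C\delta$, by Lemma \ref{canonical}. So the sum is less than $r_0$ when first $\delta$ and then $\e$ are small. Lemma \ref{close} now shows that $\pi\circ\Psi\in\alpha$. We have proved the following.

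\begin{theorem}\label{upper}
For each $k$ there are $\delta_0>0$ and $C_k$ with the following property. Let $\phi$ be a discrete family in a class $\alpha$, on a complex $X$ of dimension at most $k$, with masses at most $W$ and $\mathbf f(\phi)\le\delta\le\delta_0$. Then for all sufficiently small $\e$ there is a continuous map $\Psi:X\to\cM(L)$ with $\pi\circ\Psi\in\alpha$ and
$$\max_XE_\e(\Psi)^{1/2}\le\big(2\pi(1+\delta)(W+2\delta)\big)^{1/2}+C_k\sqrt\delta .$$
Consequently $\limsup_{\e\to0}\cW_\e(\Pi)\le2\pi\bW(\Pi)$ for every $\Pi$ as in Theorem \ref{main}.
\end{theorem}

\begin{remark}
How small $\e$ must be depends on the system of faces, and hence on $\phi$. The argument gives no rate of convergence.
\end{remark}

\section{Comparison with hypersurfaces and with monopoles}

In codimension one, the members of a sweepout bound regions, and the approximating objects are real-valued functions. Regions can be combined by unions and intersections, and functions by maxima and minima. This order structure is available in the setting of \cite{D}, and it has no counterpart in codimension two. There is also a new topological constraint, because the phase of a section is determined globally by its zero set. In our construction the product keeps track of the phase, and \eqref{triangle} supplies the energy estimate.

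The product is used differently here and in \cite{J}. There the factors solve the equations and their zero sets stay apart. The product is then an approximate solution, which a fixed point argument corrects. For min-max we need only an upper bound for the energy. The cross term in \eqref{triangle} is of order $\sqrt{W\delta}$ however the zero sets meet, so neither separation nor nondegeneracy is required. In exchange, Theorem \ref{main} compares only the critical values. It does not assert that the two constructions produce the same varifolds.

\section{From families of pairs to sweepouts}

This section proves the converse of Theorem \ref{upper}.

\begin{theorem}\label{lower}
Given $\Lambda$, $k$ and $\delta>0$, there is $\e_1>0$ with the following property. Let $\e\le\e_1$, let $\dim X\le k$, and let $\Psi:X\to\cM(L)$ be continuous with $E_\e(\Psi)\le\Lambda$. Then there is a discrete family $\phi$ in the class of $\pi\circ\Psi$ with
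$$\mathbf f(\phi)\le\delta,\qquad 2\pi\max_v\bM(\phi(v))\le\Lambda+\delta .$$
Consequently $2\pi\bW(\Pi)\le\liminf_{\e\to0}\cW_\e(\Pi)$ for every $\Pi$ as in Theorem \ref{main}.
\end{theorem}

As in \cite{PPS}, the gradient flow is used to rule out concentration of mass. Section 5.1 then approximates the pairs by cycles, Section 5.2 improves fineness in the flat distance to fineness in mass, and Section 5.3 combines the two.

\subsection{Approximating pairs by cycles}

Put $\Lambda'=\Lambda+\delta/2$. Call a smooth pair \emph{tame} if its energy is at most $\Lambda'$ and it satisfies the estimate in (K2) with the constant $C(M,\Lambda')$. For a constant $C_2$, let $\cK$ be the set of $T\in\cZ(L)$ such that
$$2\pi\bM(T)\le\Lambda',\qquad\|T\|(B_r(p))\le C_2r^{n-2}\quad\text{for all }p\in M,\ r\le1.$$
By the Federer--Fleming compactness theorem, $\cK$ is compact in the flat topology.

\begin{lemma}\label{tame}
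For a suitable $C_2=C_2(M,\Lambda')$, we have $d(\nu\Psi,\Gamma(\cK))\to0$ as $\e\to0$, uniformly over tame pairs $\Psi$.
\end{lemma}

\begin{proof}
Take any sequence of tame pairs $\Psi_m$ with $\e_m\to0$. By (K3), a subsequence has $J(\Psi_m)\to2\pi T$ with $2\pi\bM(T)\le\Lambda'$. Since $|J|\le Ce_\e$, lower semicontinuity of mass on open balls gives $T\in\cK$. By Lemma \ref{converge}, $\nu\Psi_m\to\Gamma(T)$ along this subsequence.
\end{proof}

\subsection{Refining a discrete family}

The following is a version of the interpolation theorems of Pitts \cite{P} and Marques--Neves \cite[Section 13]{MN}. We prove it in the form that we need.

\begin{lemma}\label{refine}
Let $\cK\subset\cZ(L)$ be a set of cycles of mass at most $W$ such that $\sup_{T\in\cK,\,p\in M}\|T\|(B_r(p))\to0$ as $r\to0$. Given $k$ and $\eta>0$, there is $\gamma>0$ with the following property.

Let $v\mapsto T_v\in\cK$ be defined on the vertices of a complex $X$ of dimension at most $k$, with $\bF(T_v-T_{v'})<\gamma$ on every edge. Then it extends to a discrete family $y\mapsto T_y$ on a subdivision of $X$, with fineness at most $\eta$ and masses at most $W+\eta$. Moreover, $\bF(T_y-T_v)\le\eta$ whenever $y$ lies in an original simplex with vertex $v$. The extension is zero on every simplex at whose vertices the given cycles are zero.
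\end{lemma}

\begin{proof}
Let $\beta>0$, to be fixed at the end. Choose a small $r$ with $\|T\|(B_{2r}(p))\le\beta$ for all $T\in\cK$ and all $p$. Let $p_1,\dots,p_N$ be a maximal $r$-separated set, and put $B_i=B_{2r}(p_i)$. Each $B_i$ meets at most $N_0=N_0(M)$ of these balls. For each edge $vv'$, choose an integral current of mass less than $\gamma$ with boundary $T_v-T_{v'}$, taking it to be zero if $T_v=T_{v'}$. Let $\mu_\sigma$ be the sum of the mass measures of these currents over the edges of $\sigma$. Then $\mu_\sigma(M)\le(k+1)^2\gamma$.

We extend over the skeleta. We shall find constants $c_l$, depending only on $l$ and $M$, such that the following hold for all vertices $y$, and all adjacent vertices $y,y'$, of the subdivision of an $l$-simplex $\sigma$.
\begin{itemize}
\item[(i)] $\bM(T_y)\le W+c_l\beta$ and $\bM(T_y-T_{y'})\le c_l\beta$. Also $\|T_y\|(B_i)\le c_l\beta$ for all $i$.
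\item[(ii)] For each vertex $v$ of $\sigma$ we have $T_y-T_v=\partial Q$, with $Q$ integral and $\|Q\|\le c_l\mu_\sigma$.
\end{itemize}
For $l=0$ take $c_0=1$. Suppose the family has been defined on $\partial\sigma$, where $\dim\sigma=l$. Fix a vertex $v$ of $\sigma$ and put $c=c_{l-1}+1$. For each vertex $y$ of the subdivided boundary, (ii) gives $T_y=T_v+\partial Q_y$ with $\|Q_y\|\le c\mu_\sigma$.

Let $f_i=\min_{m\le i}\operatorname{dist}(\cdot,p_m)$. For almost every $s$, the slice of each $Q_y$ by $f_i$ at level $s$ has mass at most $c\,\frac{d}{ds}\mu_\sigma(\{f_i<s\})$. This bound does not depend on $y$. Choose such an $s\in(r,2r)$ for which the sum over $i$ of these derivatives is at most $2N\mu_\sigma(M)/r$. The sets
$$U_1=\{f_1<s\},\qquad U_i=\{f_i<s\}\setminus\{f_{i-1}<s\}\quad(i\ge2)$$
partition $M$, and $U_i\subset B_i$. If $\gamma$ is small enough, then for all $y$ and $i$
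\begin{equation}\label{slice}
\bM\big(\partial(Q_y\res U_i)-(T_y-T_v)\res U_i\big)\le4cN\mu_\sigma(M)/r\le\beta/N.
\end{equation}

For each $i$, let $y_i$ be a vertex of the subdivided boundary that minimizes $\|T_y\|(U_i)$. For $0\le i\le N$ define
$$T_{y,i}=T_v+\sum_{m\le i}\partial(Q_{y_m}\res U_m)+\sum_{m>i}\partial(Q_y\res U_m).$$
Then $T_{y,0}=T_y$, and $T_{y,N}$ does not depend on $y$. By \eqref{slice}, $T_{y,i}$ differs from
$$\sum_{m\le i}T_{y_m}\res U_m+\sum_{m>i}T_y\res U_m$$
by a current of mass at most $\beta$. The choice of the $y_m$ and the inductive hypothesis now give
\begin{align*}
\bM(T_{y,i})&\le\bM(T_y)+\beta,\\
\|T_{y,i}\|(B_m)&\le(N_0c_{l-1}+1)\beta,\\
\bM(T_{y,i}-T_{y',i})&\le\bM(T_y-T_{y'})+2\beta,\\
\bM(T_{y,i}-T_{y,i-1})&\le(2c_{l-1}+2)\beta .
\end{align*}
Also, $T_{y,i}-T_v$ bounds a current whose mass measure is at most $c\mu_\sigma$.

Write $\sigma$ as the collar $\partial\sigma\times[0,N]$ together with a cone. Triangulate the prisms of the collar without adding vertices. Assign $T_{y,i}$ to the vertex $(y,i)$, and the common value $T_{y,N}$ to the apex of the cone. Then (i) and (ii) hold for a suitable $c_l$.

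Finally, choose $\beta$ with $c_k\beta\le\eta$. Then choose $\gamma$ so that \eqref{slice} holds at every stage and $c_k(k+1)^2\gamma\le\eta$.
\end{proof}

\subsection{Completing the proofs}

\begin{proof}[Proof of Theorem \ref{lower}]
Smooth the family, keeping its energy at most $\Lambda'$, and run the gradient flow until time $2$. By (K1) and (K2), we may thus assume that every $\Psi(x)$ is tame.

Choose $\eta\le\delta/4\pi$ so small that $\bF(T-T')\le\eta$ implies $d(\Gamma(T),\Gamma(T'))<r_0/2$. Since $n\ge3$, Lemma \ref{refine} applies to the set $\cK$ of Section 5.1, with $W=\Lambda'/2\pi$. Let $\gamma$ be the resulting number. The map $\Gamma$ is continuous and injective on the compact set $\cK$. So there is $\zeta\in(0,r_0/4)$ such that, for $T,T'\in\cK$,
$$d(\Gamma(T),\Gamma(T'))<3\zeta\quad\Longrightarrow\quad\bF(T-T')<\gamma .$$
Choose $\e_1$ so that the distance in Lemma \ref{tame} is less than $\zeta$ for $\e\le\e_1$. None of these choices depends on $X$ or $\Psi$.

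Triangulate $X$ so finely that $h=\nu\circ\Psi$ has oscillation less than $\zeta$ on each simplex. For each vertex $v$ choose $T_v\in\cK$ with $d(h(v),\Gamma(T_v))<\zeta$, taking $T_v=0$ on $Y$ in the based case. Then $\bF(T_v-T_{v'})<\gamma$ on every edge. Lemma \ref{refine} gives a discrete family $\phi$ with the required fineness and masses. If $x$ and a new vertex $y$ lie in the same original simplex, then
$$d\big(h(x),\Gamma(\phi(y))\big)<2\zeta+r_0/2<r_0 .$$
So $\phi$ belongs to the class of $h$, which is that of $\pi\circ\Psi$.

For the last assertion, apply this with any $\Lambda>\liminf\cW_\e(\Pi)$ and let $\delta\to0$.
\end{proof}

Theorems \ref{upper} and \ref{lower} together prove Theorem \ref{main}. \qed

\end{document}
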